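\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}

\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sq}{\subseteq}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
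\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Tight closure, plus closure and finite covers for rings with \\ finite $F$-representation type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that tight closure equals plus closure in every domain $R$ with finite $F$-representation type, and that a single module-finite extension computes it in all modules. In particular, $R$ is a splinter if and only if it is strongly $F$-regular. For an arbitrary $F$-finite domain, we show that such an extension exists exactly when there is a smallest nonzero ideal stable under differential operators. We also prove that the absolute integral closure of $R$ is a filtered colimit of direct sums of copies of one finitely generated module, and that normal singularities with finite $F$-representation type have finite local fundamental group. It follows that a complex normal surface singularity has finite $F$-representation type in a dense set of reductions if and only if it is log terminal.
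\end{abstract}

\section{Introduction}

Let $R$ be an $F$-finite domain of characteristic $p>0$, and let $R^+$ be its integral closure in an algebraic closure of its fraction field. The tight closure $I^*$ of an ideal \cite{HH90} is defined through Frobenius, while the plus closure $I^+ = IR^+ \cap R$ is defined through finite covers. One always has $I^+ \sq I^*$. Two questions about this inclusion have guided much of the subject.
\begin{enumerate}[(1)]
\item For which rings is $I^* = I^+$ for all ideals $I$?
\item If $R$ is a splinter, i.e., a direct summand of each of its finite extensions, is $R$ strongly $F$-regular?
\end{enumerate}

The equality in (1) holds for parameter ideals \cite{Smi94}, and for homogeneous primary ideals in two-dimensional graded domains over finite fields \cite{Bre06}. It holds for all ideals when $R$ has an $F$-regular finite extension \cite{Smi01}, and when $R$ is a simple module over its ring $\cD$ of differential operators \cite{Smi95}. It fails in general, because plus closure commutes with localization and tight closure does not \cite{BM10}. Question (2) has a positive answer for $\mathbb{Q}$-Gorenstein rings \cite{Sin99} and, more generally, when the anticanonical algebra is finitely generated \cite{CEMS18}.

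We study these questions for rings with \emph{finite $F$-representation type} (FFRT) \cite{SVdB97}, and for the larger class of rings all of whose completions have FFRT. The latter condition, called CL-FFRT, is due to Quinlan-Gallego \cite{QG23}. Such rings need not be $F$-pure, Cohen--Macaulay or $\mathbb{Q}$-Gorenstein, yet they share several finiteness properties of regular rings. Yao showed that FFRT forces tight closure to commute with localization, and described it in terms of summands of Frobenius pushforwards \cite{Yao05}. Local cohomology has finitely many associated primes \cite{TT08}, and Quinlan-Gallego extended this to iterated local cohomology by building a theory of $F$-modules over the noncommutative ring $\End_R(F^a_* R)$ \cite{QG23}.

All of these results concern the Frobenius map. In this paper we show that the same hypothesis controls \emph{arbitrary} finite covers. Our model is again a regular domain $R$, for which:
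\begin{enumerate}[(a)]
\item Tight closure and plus closure agree, since both are trivial.
\item The $R$-module $R^+$ is flat \cite{HH92}.
\item If $R$ is strictly henselian, it has no nontrivial cover that is \'etale in codimension one.
\end{enumerate}

Section \ref{scn-background} collects preliminaries. In Section \ref{scn-periodic} we isolate the one consequence of CL-FFRT that we need, the existence of an \emph{$F$-periodic} module. Section \ref{scn-plus} explains how to build finite extensions out of such a module, and Section \ref{scn-tight} contains our main result, which extends (a).

\begin{theorem*}[Cor.~\ref{cor-main}]
Let $R$ be a domain with {\upshape CL-FFRT}. There is a module-finite extension $R \sq S$ such that $0^*_N = \ker(N \to N \otimes_R S)$ for every $R$-module $N$. In particular:
\begin{enumerate}[(i)]
\item We have $I^* = IS \cap R = I^+$ for every ideal $I \sq R$.
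\item The ring $R$ is a splinter if and only if it is strongly $F$-regular.
\item The test ideal of $R$ is the image of the evaluation map $\Hom_R(S,R) \to R$.
\end{enumerate}
\end{theorem*}

We deduce this from a criterion that applies to all $F$-finite domains.

\begin{theorem*}[Thm.~\ref{thm-criterion}]
An $F$-finite domain has a module-finite extension that computes tight closure in all modules if and only if it has a smallest nonzero $\cD$-stable ideal.
\end{theorem*}

In the analogue of (b), the ring $\End_R(F^a_* R)$ takes the place of $R$, as it does in \cite{QG23}.

\begin{theorem*}[Cor.~\ref{cor-flat}]
Let $R$ be a domain with {\upshape CL-FFRT}. For some $a \geq 0$, the $R$-module $R^+$ is a filtered colimit of finite direct sums of copies of $F^a_* R$, and $\Hom_R(F^a_* R, R^+)$ is flat over $\End_R(F^a_* R)$. All iterated local cohomology modules of $R^+$ have finitely many associated primes in $R$.
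\end{theorem*}

Section \ref{scn-pi1} is devoted to (c). For strongly $F$-regular rings the finiteness of the local fundamental group is due to Carvajal-Rojas, Schwede and Tucker \cite{CST18}. We need no assumption on $F$-singularities, and we allow covers of degree divisible by $p$.

\begin{theorem*}[Thm.~\ref{thm-pi1}]
Let $R$ be a complete local normal domain with {\upshape FFRT} and algebraically closed residue field, and let $X_1, \dots, X_t$ be the indecomposable summands of the modules $F^e_* R$. The \'etale fundamental group of the regular locus of $\Spec(R)$ is finite, of order at most $\sum_i (\rk X_i)^2$.
\end{theorem*}

This gives an obstruction to FFRT of a different kind from those in \cite{HO20} and \cite{Mal22}. In dimension two and large characteristic it is the only obstruction. The following was proved for graded rings by Hara and Ohkawa \cite{HO20}.

\begin{theorem*}[Thm.~\ref{thm-surfaces}]
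The general reduction to positive characteristic of a complex normal surface singularity has {\upshape FFRT} if the singularity is log terminal, and fails to have {\upshape FFRT} otherwise.
\end{theorem*}

\begin{remark}
We do not settle question (2) for arbitrary rings. We also leave open whether every domain with FFRT has a strongly $F$-regular finite extension. This is so in the examples we know, and it would give a second proof of (i). Condition (c) of Theorem \ref{thm-criterion} is a weak form of that statement.
\end{remark}

\section{Background} \label{scn-background}

Unless stated otherwise, $R$ is a Noetherian $F$-finite domain of characteristic $p>0$. A \emph{finite extension} of $R$ is a module-finite $R$-subalgebra of $R^+$.

\subsection{Frobenius and differential operators}

We use the conventions of \cite{QG23}. For an $R$-module $M$, the module $F^e_* M$ is the abelian group $M$ on which $r \in R$ acts as $r^{p^e}$. Thus $\Hom_R(F^i_* M, F^j_* N)$ is a set of additive maps $M \to N$, and it is contained in $\Hom_R(F^{i+e}_* M, F^{j+e}_* N)$ for every $e \geq 0$. We put
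$$\cD(M,N) := \bigcup_{e \geq 0} \Hom_R(F^e_* M, F^e_* N), \qquad \cD := \cD(R,R).$$
These are the differential operators in the sense of Grothendieck \cite{Yek92}. A \emph{$\cD$-ideal} is a $\cD$-submodule of $R$. Note that $R$ has a smallest nonzero $\cD$-ideal if and only if there is a nonzero element that lies in $\cD \cdot d$ for all nonzero $d \in R$.

\subsection{Tight closure}

Let $N$ be an $R$-module, not necessarily finitely generated. An element $u \in N$ lies in $0^*_N$ if there is a nonzero $d \in R$ such that $u \otimes d = 0$ in $N \otimes_R F^e_* R$ for all $e \gg 0$. For an ideal $I$ we have $I^*/I = 0^*_{R/I}$. The \emph{test ideal} is the intersection of the annihilators of all the modules $0^*_N$. We say that $R$ is \emph{strongly $F$-regular} if every nonzero $d \in R$ is sent to $1$ by some $R$-linear map $F^e_* R \to R$.

Given an integer $b>0$, we call a nonzero $c \in R$ a \emph{$b$-test element} if for every nonzero $d \in R$ there exist $j>0$ and $\psi \in \Hom_R(F^{jb}_* R, R)$ with $\psi(d) = c$. Such elements exist, by \cite{HH89} (see \cite[Lem.~3.6]{ST12}), and a nonzero multiple of a $b$-test element is again one. By applying the definition to $d=c$ and composing, we see that $j$ can be taken arbitrarily large.

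\begin{lemma} \label{lemma-tight}
Let $N$ be an $R$-module.
\begin{enumerate}[(i)]
\item If $c$ is a $1$-test element and $u \in 0^*_N$, then $u \otimes c = 0$ in $N \otimes_R F^e_* R$ for all $e \geq 0$.
\item If $S$ is a finite extension of $R$, then $\ker(N \to N \otimes_R S) \sq 0^*_N$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take $d$ as in the definition of $0^*_N$, and take $\psi: F^j_* R \to R$ with $\psi(d)=c$ and $j \gg 0$. Then apply $\id_N \otimes \psi$ to the equation $u \otimes d = 0$ in $N \otimes_R F^{e+j}_* R$. For (ii), choose $\phi \in \Hom_R(S,R)$ with $\phi(1) \neq 0$. For every $e$, the $R$-linear map $\phi \circ F^e: S \to F^e_* R$ sends $1$ to $\phi(1)$.
\end{proof}

The next lemma converts the vanishing of tensors into the existence of homomorphisms. It is a case of elementary duality for modules (see \cite{Pre09}).

\begin{lemma} \label{lemma-duality}
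Let $(X_i)$ be a family of finitely generated $R$-modules, with chosen elements $x_i \in X_i$. There exist an $R$-module $N$ and an element $u \in N$ with the following property: for every $R$-module $Y$ and every $y \in Y$, we have $u \otimes y = 0$ in $N \otimes_R Y$ if and only if $y$ is a finite sum $\sum_i \psi_i(x_i)$ with $\psi_i \in \Hom_R(X_i,Y)$.
\end{lemma}
\begin{proof}
Write $X_i$ as the cokernel of a matrix $A_i: R^{m_i} \to R^{n_i}$, and lift $x_i$ to $v_i \in R^{n_i}$. Let $N$ be the cokernel of
$$\bigoplus_i R^{n_i} \longrightarrow R \oplus \bigoplus_i R^{m_i}, \qquad (w_i) \longmapsto \Big( \sum_i v_i^T w_i, \ (A_i^T w_i) \Big),$$
and let $u$ be the class of $(1,0)$. Then $u \otimes y = 0$ exactly when there is $(w_i) \in \bigoplus_i Y^{n_i}$ with $A_i^T w_i = 0$ for all $i$ and $\sum_i v_i^T w_i = y$. The solutions of $A_i^T w_i=0$ are the homomorphisms $X_i \to Y$.
\end{proof}

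\subsection{Direct summands}

For a finitely generated module $M$, let $\add(M)$ be the class of direct summands of the modules $M^n$. Thus $X \in \add(M)$ if and only if $\id_X = \sum_t \beta_t \circ \alpha_t$ for finitely many maps $\alpha_t: X \to M$ and $\beta_t: M \to X$.

Suppose that $(R,\fm,k)$ is complete local, so that finitely generated modules satisfy the Krull--Schmidt theorem. The \emph{radical} $\rad(X,Y) \sq \Hom_R(X,Y)$ consists of the maps none of whose components between indecomposable summands is an isomorphism. The radical is closed under composition with arbitrary maps on either side, and $\rad(X,X)$ is the Jacobson radical of $\End_R(X)$. If $k$ is algebraically closed then $\End_R(X)/\rad(X,X) = k$ for $X$ indecomposable. Since a torsion-free module $X$ has at most $\rk X$ indecomposable summands, in this case we get
\begin{equation} \label{eq-rad-bound}
\dim_k \Hom_R(X,Y)/\rad(X,Y) \leq \rk X \cdot \rk Y \qquad \text{for $X$, $Y$ torsion-free.}
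\end{equation}

\begin{lemma} \label{lemma-radical}
Let $(R,\fm)$ be complete local and $M$ be finitely generated. There is an integer $n$ such that every composition $Z_0 \to \cdots \to Z_n$ of $n$ radical maps between modules in $\add(M)$ has image in $\fm Z_n$.
\end{lemma}
\begin{proof}
Let $J$ be the Jacobson radical of the module-finite $R$-algebra $\End_R(M)$, and choose $n$ with $J^n \sq \fm \End_R(M)$. After decomposing each $Z_i$ into indecomposable summands of $M$, the components of the composition become elements of $J^n$.
\end{proof}

\section{$F$-periodic modules} \label{scn-periodic}

\begin{definition}
A nonzero finitely generated torsion-free $R$-module $M$ is \emph{$F$-periodic} if $\add(F^b_* M) = \add(M)$ for some integer $b>0$. We call $b$ a \emph{period} of $M$.
\end{definition}

Recall that a complete local ring has FFRT if only finitely many indecomposable modules occur as summands of its Frobenius pushforwards, and that $R$ has CL-FFRT if its completions at all primes have FFRT. This includes the rings with FFRT in the graded sense of \cite{SVdB97} and in the sense of \cite{Yao05}; see \cite[Prop.~3.9]{QG23}.

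\begin{proposition} \label{prop-FFRT-periodic}
If $R$ has {\upshape CL-FFRT} then $F^a_* R$ is $F$-periodic for some $a \geq 0$.
\end{proposition}
\begin{proof}
By \cite[Prop.~3.15]{QG23}, there are $a \geq 0$ and $b>0$ such that $F^a_* R$ and $F^{a+b}_* R$ have the same indecomposable summands after localizing and completing at any prime. A condition $X \in \add(Y)$ says that the composition map $\Hom_R(Y,X) \otimes_R \Hom_R(X,Y) \to \End_R(X)$ is onto, and so it can be tested on these completions.
\end{proof}

\begin{remark}
An $F$-periodic module over a finite extension of $R$ is $F$-periodic over $R$. For instance, every ring of invariants of a finite group acting on a polynomial ring has an $F$-periodic module, although some of these rings do not have FFRT \cite{HS24}.
\end{remark}

The proof of the following result is an ascending chain argument, in the spirit of the theory of roots in \cite[\S5]{QG23}.

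\begin{theorem} \label{thm-smallest}
If $R$ has an $F$-periodic module then it has a smallest nonzero $\cD$-ideal.
\end{theorem}
\begin{proof}
Let $M$ be $F$-periodic with period $b$. Put $q = p^b$ and $M_e = F^{eb}_* M$, so that $\add(M_e) = \add(M)$ for all $e \geq 0$. Below, a product $dx$ with $d \in R$ and $x \in M$ always refers to the original module structure on $M$. Define submodules
$$T_e(d) := \sum_{\phi \in \Hom_R(M_e, M)} \phi(dM) \ \sq \ M.$$
If $\phi \in \Hom_R(M_e,M)$ then $\phi(T_j(d)) \sq T_{e+j}(d)$. It follows that, for any $c,d \in R$,
\begin{equation} \label{eq-shift}
cM \sq T_j(d) \quad \Longrightarrow \quad T_e(c) \sq T_{e+j}(d) \ \text{ for all } e \geq 0.
\end{equation}

Write $\id_M = \sum_t \beta_t \circ \alpha_t$ with $\alpha_t: M \to M_1$ and $\beta_t: M_1 \to M$. For $c \in R$ and $x \in M$ we have $cx = \sum_t \beta_t(c^q \alpha_t(x)) \in T_1(c)$. By \eqref{eq-shift}, the modules $T_e(c)$ form an ascending chain. Now fix a $b$-test element $c$, and fix $e$ so large that $T_n(c) = T_e(c)$ for all $n \geq e$. Also fix $x_0 \in M$ and $\pi \in \Hom_R(M,R)$ with $c_0 := \pi(x_0) \neq 0$. We claim that $cc_0 \in \cD \cdot d$ for every nonzero $d \in R$, which will prove the theorem.

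Choose $\psi \in \Hom_R(F^{jb}_* R, R)$ with $\psi(dc_0) = c$. For each $x \in M$, the map $[y \mapsto \psi(\pi(y))x]$ lies in $\Hom_R(M_j,M)$ and sends $dx_0$ to $cx$. Hence $cM \sq T_j(d)$. Setting $n = e+j$ and using \eqref{eq-shift}, we obtain
$$T_n(c) = T_e(c) \sq T_n(d).$$
Next write $\id_{M_n} = \sum_t \beta'_t \circ \alpha'_t$ with $\alpha'_t: M_n \to M$ and $\beta'_t: M \to M_n$. Each $\alpha'_t(cx_0)$ lies in $T_n(c)$, and hence in $T_n(d)$. Therefore
$$cx_0 = \sum_t \beta'_t \alpha'_t(cx_0) = \sum_s \delta_s(dx_s)$$
for finitely many $\delta_s \in \End_R(M_n)$ and $x_s \in M$. The map $[r \mapsto \sum_s \pi \delta_s(rx_s)]$ is linear over $R^{q^n}$, so it belongs to $\cD$, and it sends $d$ to $cc_0$.
\end{proof}

\section{The absolute integral closure} \label{scn-plus}

We now produce finite extensions from purely module-theoretic data.

\begin{definition}
Let $q = p^b$ with $b>0$. A \emph{$q$-Frobenius action} on an $R$-module $X$ is an $R$-linear map $\iota: X \to F^b_* X$. Given such an action, an $R$-linear map $\psi: X \to R^+$ is \emph{equivariant} if $\psi(\iota(x)) = \psi(x)^q$ for all $x \in X$.
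\end{definition}

The following lemma is a relative of the equational lemmas of Hochster--Huneke \cite{HH92} and Huneke--Lyubeznik \cite{HL07}. We will apply it to Frobenius actions that come from decompositions of modules, rather than from cohomology.

\begin{lemma} \label{lemma-extension}
Let $X$ be a finitely generated $R$-module with a $q$-Frobenius action $\iota$, and let $N \sq X$ be a submodule with $\iota(N) \sq N$. Every equivariant map $\psi: N \to R^+$ extends to an equivariant map $X \to R^+$.
\end{lemma}
\begin{proof}
Let $L$ be the fraction field of $R^+$, which is algebraically closed. Put $V = X \otimes_R L$ and $W = N \otimes_R L \sq V$. We extend $\iota$ to $V$ by $\iota(x \otimes \lambda) = \iota(x) \otimes \lambda^q$, and we extend $\psi$ to an $L$-linear map $W \to L$, which is still equivariant. By the theorem of Hasse--Witt and Lang (see \cite[\S14]{Mum70}), we have
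$$V = V_{\rm nil} \oplus (V^\iota \otimes_{\F_q} L),$$
where $\iota$ is nilpotent on $V_{\rm nil}$ and $V^\iota$ is the $\F_q$-vector space of fixed vectors. The same holds for $W$, with $W_{\rm nil} \sq V_{\rm nil}$ and $W^\iota \sq V^\iota$. Equivariance implies that $\psi$ kills $W_{\rm nil}$ and maps $W^\iota$ to $\F_q$. Extend $\psi|_{W^\iota}$ to an $\F_q$-linear form on $V^\iota$, and then to an $L$-linear form on $V$ that kills $V_{\rm nil}$. The result is an equivariant extension $\widetilde\psi: V \to L$ of $\psi$.

The image of $X$ under $\widetilde\psi$ is a finitely generated $R$-submodule of $L$ that is closed under $q$-th powers. For $y$ in this image, the chain of submodules $\sum_{i \leq e} R y^{q^i}$ must therefore stabilize. This gives a monic equation for $y$, so $y \in R^+$.
\end{proof}

\begin{theorem} \label{thm-plus}
Let $M$ be an $F$-periodic $R$-module. Every $R$-linear map from a finitely generated module to $R^+$ factors through $M^n$ for some $n$.
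\end{theorem}
\begin{proof}
It is enough to factor the inclusion $S \to R^+$ of a finite extension. Let $\alpha: S \to X := M^n$ be the map whose components are a set of generators of $\Hom_R(S,M)$. Every map from $S$ to a module in $\add(M)$ factors through $\alpha$. In particular $\alpha$ is injective, because $S$ embeds in a direct sum of copies of $M$.

Let $b$ be a period of $M$ and put $q = p^b$. The map $[x \mapsto \alpha(x^q)]$ is an $R$-linear map from $S$ to $F^b_* X$, and $F^b_* X \in \add(M)$. Hence there is an $R$-linear map $\iota: X \to F^b_* X$ with
$$\iota(\alpha(x)) = \alpha(x^q) \qquad \text{for all } x \in S.$$
In other words, $\alpha$ identifies $S$ with an $\iota$-stable submodule of $X$ on which the inclusion into $R^+$ is equivariant. By Lemma \ref{lemma-extension}, this inclusion extends to $X$.
\end{proof}

\begin{corollary} \label{cor-flat}
Suppose that $R$ has {\upshape CL-FFRT}, and choose $a$ as in Proposition \ref{prop-FFRT-periodic}.
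\begin{enumerate}[(i)]
\item The module $R^+$ is a filtered colimit of finite direct sums of copies of $F^a_* R$.
\item The right $\End_R(F^a_* R)$-module $\Hom_R(F^a_* R, R^+)$ is flat.
\item If $\cT = H^{i_1}_{I_1} \circ \cdots \circ H^{i_r}_{I_r}$ for ideals $I_1, \dots, I_r \sq R$, then $\Ass_R \cT(R^+)$ is contained in $\Ass_R \cT(R)$. In particular, it is finite.
\end{enumerate}
\end{corollary}
\begin{proof}
By a criterion of Lenzing \cite{Len83}, statement (i) is equivalent to the factorization property in Theorem \ref{thm-plus}. The functors $\Hom_R(F^a_* R, -)$ and $\cT$ commute with filtered colimits. The first one exhibits the module in (ii) as a filtered colimit of free modules. For (iii), an associated prime of a filtered colimit is associated to one of its terms, and $\cT(F^a_* R) \cong F^a_* \cT(R)$ has the same associated primes as $\cT(R)$. The latter set is finite by \cite[Cor.~6.8]{QG23}.
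\end{proof}

When $R$ is regular we may take $a=0$, and we recover the flatness of $R^+$. For complete local rings, Theorem \ref{thm-plus} has a converse. The existence of an $F$-periodic module is therefore a property of the finite covers of $R$, which can be stated without mentioning Frobenius.

\begin{proposition}
Let $(R,\fm)$ be complete local. Suppose that there is a finitely generated module $M_0$ such that, for every finite extension $S$, the inclusion $S \to R^+$ factors through a module in $\add(M_0)$. Then $R$ has an $F$-periodic module.
\end{proposition}
\begin{proof}
Let $\mathcal{P}$ be the class of finitely generated modules that admit a pure embedding in $R^+$. It is closed under direct summands. It is also closed under $F_*$, since restriction of scalars preserves purity and $F_* R^+ \cong R^+$. A pure embedding $X \to R^+$ factors through a map $X \to M_0^n$, which is pure and hence split. Thus $\mathcal{P} \sq \add(M_0)$.

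Suppose that $\mathcal{P}$ contains no nonzero module. Let $Z \in \add(M_0)$ be indecomposable and let $f: Z \to R^+$ be any map. Since $f$ is not pure, there is a finite extension $S \supseteq f(Z)$ for which $Z \to S$ does not split. Factoring $S \to R^+$ through some $Z' \in \add(M_0)$, we see that $f$ factors through a radical map $Z \to Z'$. Taking direct sums, the same holds for every $Z \in \add(M_0)$. We now start from a map $Z \to R^+$ whose image contains $1$, and iterate. Lemma \ref{lemma-radical} gives $1 \in \fm R^+$, a contradiction.

The direct sum $M$ of the finitely many indecomposable modules in $\mathcal{P}$ is therefore nonzero and torsion-free, and $F_* M \in \add(M)$. The descending chain of classes $\add(F^e_* M)$ stabilizes, so $F^e_* M$ is $F$-periodic for $e \gg 0$.
\end{proof}

\section{Tight closure and plus closure} \label{scn-tight}

\begin{theorem} \label{thm-criterion}
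For an $F$-finite domain $R$, the following are equivalent:
\begin{enumerate}[(a)]
\item The ring $R$ has a smallest nonzero $\cD$-ideal.
\item There is a finite extension $S$ such that $0^*_N = \ker(N \to N \otimes_R S)$ for every $R$-module $N$.
\item There is a finite extension $S$ such that every nonzero $d \in R$ is sent to $1$ by a differential operator in $\cD(R,S)$.
\end{enumerate}
When these conditions hold, $S$ in (b) can be chosen so that there exist a $1$-test element $c$, an integer $e \geq 0$, and an $R$-linear map $\psi: F^e_* R \to S$ with $\psi(c) = 1$.
\end{theorem}
\begin{proof}
Assume (a). Multiplying a $1$-test element by a nonzero element of the smallest nonzero $\cD$-ideal, we get a $1$-test element $c$ that lies in every nonzero $\cD$-ideal. In particular $c \in \cD \cdot c^p$, so there are $e \geq 0$ and $\delta \in \End_R(F^{e+1}_* R)$ with $\delta(c^p) = c$. The map
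$$\iota := \delta \circ F: \ F^e_* R \longrightarrow F^{e+1}_* R$$
is a $p$-Frobenius action on $X := F^e_* R$, and it fixes $c$. The submodule of $X$ generated by $c$ is $\{r^{p^e} c \mid r \in R\}$. It is stable under $\iota$, and the map $[r^{p^e} c \mapsto r]$ from it to $R^+$ is equivariant, because $\iota(r^{p^e} c) = (r^p)^{p^e} c$. By Lemma \ref{lemma-extension} there is an $R$-linear map $\psi: F^e_* R \to R^+$ with $\psi(c) = 1$. Let $S$ be the finite extension generated by the image of $\psi$.

If $u \in 0^*_N$, then $u \otimes c = 0$ in $N \otimes_R F^e_* R$ by Lemma \ref{lemma-tight}(i). Applying $\id_N \otimes \psi$ gives $u \otimes 1 = 0$ in $N \otimes_R S$. The reverse inclusion is Lemma \ref{lemma-tight}(ii). This proves (b), as well as the last assertion.

Assume (b), and fix a nonzero $d \in R$. Apply Lemma \ref{lemma-duality} to the family of elements $d \in F^e_* R$, for $e \geq 0$. The resulting element $u \in N$ satisfies $u \otimes d = 0$ in $N \otimes_R F^e_* R$ for every $e$, so $u \in 0^*_N$. By (b) we have $u \otimes 1 = 0$ in $N \otimes_R S$. Hence there are finitely many maps $\psi_e \in \Hom_R(F^e_* R, S)$ with $\sum_e \psi_e(d) = 1$. Now $F^e \circ \psi_e: F^e_* R \to F^e_* S$ is a differential operator that sends $d$ to $\psi_e(d)^{p^e}$. The set $\cD(R,S) \cdot d$ is an ideal of $S$ that contains these powers, so it is the unit ideal. This proves (c).

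Finally, assume (c), and choose $\phi \in \Hom_R(S,R)$ with $\phi(1) \neq 0$. If $\theta \in \cD(R,S)$ sends $d$ to $1$, then $\phi \circ \theta \in \cD$ sends $d$ to $\phi(1)$. Thus $\phi(1)$ lies in every nonzero $\cD$-ideal, and (a) holds.
\end{proof}

\begin{corollary} \label{cor-main}
Suppose that $R$ has {\upshape CL-FFRT} or, more generally, that it has an $F$-periodic module. There is a finite extension $S$ such that $0^*_N = \ker(N \to N \otimes_R S)$ for every $R$-module $N$. Moreover:
\begin{enumerate}[(i)]
\item We have $I^* = IS \cap R = I^+$ for every ideal $I \sq R$.
\item The following are equivalent: $R$ is a splinter; the inclusion $R \to S$ splits; $R$ is strongly $F$-regular.
\item The test ideal of $R$ is $\{\phi(1) \mid \phi \in \Hom_R(S,R)\}$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Proposition \ref{prop-FFRT-periodic} and Theorem \ref{thm-smallest}, condition (a) of Theorem \ref{thm-criterion} holds. Let $S$, $c$ and $\psi: F^e_* R \to S$ be as in that theorem. Taking $N = R/I$ gives $I^* = IS \cap R$. This ideal is contained in $I^+$, and $I^+ \sq I^*$ by Lemma \ref{lemma-tight}(ii), so (i) follows.

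For (iii), every element $\phi(1)$ kills $\ker(N \to N \otimes_R S)$. Conversely, let $u \in N$ be the element attached by Lemma \ref{lemma-duality} to $1 \in S$. Then $u \in 0^*_N$, and taking $Y=R$ in that lemma shows that the annihilator of $u$ is exactly the set of all $\phi(1)$.

For (ii), suppose that $\sigma: S \to R$ is a splitting. Given a nonzero $d \in R$, choose $\chi: F^j_* R \to R$ with $\chi(d) = c$. Then $\sigma \circ \psi \circ \chi: F^{e+j}_* R \to R$ sends $d$ to $1$, so $R$ is strongly $F$-regular. Strongly $F$-regular rings are splinters \cite{HH89}, and the remaining implication is trivial.
\end{proof}

\section{Applications to fundamental groups} \label{scn-pi1}

As in \cite{CST18}, we use the trace map to compare summands before and after passing to a cover. The $F$-signature, which drives the argument there, vanishes when $R$ is not strongly $F$-regular. We work instead with all the summands of an $F$-periodic module.

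\begin{setup} \label{setup}
Let $(R,\fm,k)$ be a complete local normal domain of characteristic $p$ with $k$ algebraically closed, and fix a coefficient field $k \sq R$. Let $U \sq \Spec(R)$ be an open subset whose complement has codimension at least two. Let $R'$ be the normalization of $R$ in a connected Galois \'etale cover of $U$, with group $G$. It is a complete local normal domain with residue field $k$. For a reflexive $R$-module $X$, we write $X'$ for the reflexive hull of $R' \otimes_R X$.
\end{setup}

The group $G$ acts on $X'$ with invariants $X$, and we put $\Tr = \sum_{g \in G} g: X' \to X$. For every reflexive $R'$-module $Y$ we have isomorphisms
$$\Hom_{R'}(X',Y) \xrightarrow{\sim} \Hom_R(X,Y), \qquad \Hom_{R'}(Y,X') \xrightarrow{\sim} \Hom_R(Y,X),$$
given by restriction and by composition with $\Tr$. We also have natural isomorphisms $(F^e_* X)' \cong F^e_*(X')$. All of these are maps of reflexive modules, so it suffices to check that they are isomorphisms over $U$, where the cover is \'etale.

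\begin{lemma} \label{lemma-multiplicity}
In Setup \ref{setup}, let $X$ be a nonzero reflexive $R$-module and $Y$ be a reflexive $R'$-module. If $X^m$ is a direct summand of $Y$ over $R$, then $m \leq \rk_R X \cdot \rk_{R'} Y$.
\end{lemma}
\begin{proof}
Choose $R$-linear maps $\alpha_j: X \to Y$ and $\beta_i: Y \to X$, for $1 \leq i,j \leq m$, with $\beta_i \circ \alpha_j = \delta_{ij} \id_X$. Let $\alpha'_j: X' \to Y$ and $\beta'_i: Y \to X'$ be the corresponding $R'$-linear maps. Then
$$\sum_{g \in G} g \circ \beta'_i \circ \alpha'_j \circ g^{-1} = \delta_{ij} \id_{X'},$$
because both sides are $R'$-linear and they agree on $X$. Suppose that $\sum_j \lambda_j \alpha'_j \in \rad(X',Y)$ with $\lambda_j \in k$, where the radical is taken over $R'$. The Jacobson radical of $\End_{R'}(X')$ is stable under conjugation by $G$, so the displayed formula shows that it contains $\lambda_i \id_{X'}$ for each $i$. Hence all $\lambda_i$ vanish. The maps $\alpha'_j$ are thus linearly independent modulo the radical, and we conclude by \eqref{eq-rad-bound}.
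\end{proof}

\begin{theorem} \label{thm-pi1}
Let $R$ and $U$ be as in Setup \ref{setup}. Suppose that $R$ has a reflexive $F$-periodic module $M$, as is the case when $R$ has {\upshape FFRT}. If $X_1, \dots, X_t$ are the distinct indecomposable summands of $M$, then the \'etale fundamental group $\pi_1(U)$ is finite, and
$$|\pi_1(U)| \leq \sum_{i=1}^t (\rk X_i)^2.$$
\end{theorem}
\begin{proof}
If $R$ has FFRT we may take $M = F^a_* R$, which is reflexive since $R$ is normal. In general, it suffices to bound $|G|$ for every cover as in Setup \ref{setup}. Let $b$ be a period of $M$ and put $q = p^b$. As $M'$ is a finitely generated torsion-free $R$-module, there are $R$-linear maps $M' \to M^r \to M'$ whose composition is multiplication by some nonzero $c \in R$.

Regard $[x \mapsto cx]$ as an endomorphism $\mu$ of $F^{eb}_* M$. If $\mu$ is in the radical, then $c^n M \sq \fm^{[q^e]} M$, where $n$ is the integer of Lemma \ref{lemma-radical}, which does not depend on $e$. By Krull's intersection theorem this fails for large $e$. (This way of finding summands goes back to \cite{SVdB97}.) For such an $e$, there is an indecomposable $X \in \{X_1, \dots, X_t\}$ such that $\id_X$ factors as
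$$X \longrightarrow F^{eb}_* M \xrightarrow{\ \mu \ } F^{eb}_* M \longrightarrow X.$$
Applying $(-)'$, we find that $\id_{X'}$ factors through the endomorphism $[x \mapsto cx]$ of $F^{eb}_*(M')$. By the choice of $c$, it then factors $R$-linearly through $F^{eb}_*(M^r) \in \add(M)$. Therefore $X' \cong \bigoplus_i X_i^{m_i}$ as an $R$-module, for some integers $m_i$.

Lemma \ref{lemma-multiplicity} gives $m_i \leq \rk X_i \cdot \rk X$. Comparing ranks over $R$, we conclude that
\[ |G| \cdot \rk X = \sum_i m_i \rk X_i \leq \rk X \cdot \sum_i (\rk X_i)^2. \qedhere \]
\end{proof}

\begin{example}
The bound is sharp. Let $G$ be a finite group of order prime to $p$ that acts linearly and faithfully on $M = k[[x_1, \dots, x_d]]$ without pseudo-reflections, and let $R = M^G$. The $X_i$ are the modules of covariants of the irreducible representations of $G$, and their ranks are the dimensions of those representations. For $U$ the regular locus, both sides of the inequality equal $|G|$.
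\end{example}

\begin{corollary} \label{cor-fiber}
Let $R$ be as in Setup \ref{setup}, and suppose that it has {\upshape FFRT}. Let $R_1$ be a normal finite extension of $R$ that is \'etale in codimension one, and let $Y \to \Spec(R_1)$ be a proper birational morphism with $Y$ normal. Then the closed fiber $E$ of this morphism has finite \'etale fundamental group.
\end{corollary}
\begin{proof}
Choose $U$ so that its preimage $U_1 \sq \Spec(R_1)$ is \'etale over $U$, and so that $Y \to \Spec(R_1)$ is an isomorphism over $U_1$. Then $\pi_1(U_1)$ is a subgroup of $\pi_1(U)$, so it is finite. It surjects onto $\pi_1(Y)$ because $Y$ is normal, and $\pi_1(Y) \cong \pi_1(E)$ by \cite[Exp.~X, Thm.~2.1]{SGA1}.
\end{proof}

For example, cusp singularities never have FFRT. Neither does the section ring of an ample line bundle on a normal projective variety over $k$ with infinite \'etale fundamental group. Both statements hold in every positive characteristic.

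We finish with the classification for surfaces. Let $x$ be a point of a normal complex algebraic surface $X$, and choose a model of $(X,x)$ over a finitely generated subring $A \sq \C$. For a maximal ideal $s$ of $A$, let $R_s$ be the completed local ring at $x$ of the geometric fiber over $s$. A property holds for \emph{general} $s$ if it holds for all maximal ideals in a dense open subset of $\Spec(A)$. For properties of $R_s$, this is unaffected by enlarging $A$ or by replacing $X$ with an \'etale neighborhood of $x$.

\begin{theorem} \label{thm-surfaces}
If $(X,x)$ is log terminal then $R_s$ has {\upshape FFRT} for general $s$. If $(X,x)$ is not log terminal then $R_s$ fails to have {\upshape FFRT} for general $s$.
\end{theorem}
\begin{proof}
A normal surface singularity is log terminal if and only if it is a quotient singularity \cite[Prop.~4.18]{KM98}, and this happens if and only if its link $L$ has finite fundamental group \cite{Bri68}. In this case $(X,x)$ has a common \'etale neighborhood with some $(\C^2/G,0)$. For general $s$, the ring $R_s$ is then the ring of invariants of a power series ring under a group of order prime to $p$, and it has FFRT by \cite{SVdB97}.

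Suppose now that $\pi_1(L)$ is infinite. The link is an irreducible graph manifold \cite{Neu81}, so it has a finite connected cover $L_1$ with positive first Betti number (see \cite{Lue88} and \cite{AFW15}). After replacing $X$ with an \'etale neighborhood of $x$, this cover comes from a finite morphism $X_1 \to X$ of normal surfaces that is \'etale away from $x$ and has a single point $x_1$ above $x$. Let $Y \to X_1$ be a resolution whose fiber $E$ over $x_1$ has simple normal crossings support. By \cite{Mum61} we have $b_1(E) = b_1(L_1) > 0$. Hence $E$ has a component of positive genus, or its dual graph has a cycle.

Spread out $Y \to X_1 \to X$. For general $s$, the reduction of $X_1 \to X$ is a finite cover of normal surfaces that is \'etale away from $x$, and the reduction of $Y$ is a resolution whose fiber $E_s$ has the same genera and dual graph as $E$. In particular $E_s$ has connected cyclic \'etale covers of arbitrarily large degree. By Corollary \ref{cor-fiber}, $R_s$ does not have FFRT.
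\end{proof}

\end{document}
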